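\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\tp}{^{\top}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\half}{\operatorname{half}}

\begin{document}

\title[Spanning circuits and total unimodularity]{Spanning Circuits in Binary Matroids and\\ Total Unimodularity, without Decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a binary matroid on $N$ elements and $k$ of these elements, we find a circuit that contains all $k$, if there is one, in randomized time $2^kN^{O(1)}$. To our knowledge, no polynomial-time algorithm had been published even for $k=4$. The problem was known to be fixed-parameter tractable for regular matroids, by a result of Fomin, Golovach, Lokshtanov, and Saurabh (\emph{ACM Trans.~Algorithms} 2019) that rests on Seymour's decomposition theorem.

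The method comes from the shortest even cycle algorithm of Bj\"orklund, Husfeldt, and Kaski (STOC 2022). They evaluate a generating polynomial in characteristic two that is one half of a permanent-like expression, by moving to a ring designed to make the halving possible. We construct such polynomials for the circuits of a binary matroid, and a ring in which each of them is a coefficient of a single determinant.

The same approach enumerates the minors of an integer matrix that are congruent to $2$ modulo $4$. This gives a randomized test for total unimodularity that uses one matrix inversion and a constant number of matrix products, some of them in characteristic four. For $N$ rows and columns it takes time $\tilde O(N^\omega)$, improving on the cubic bound of Truemper (\emph{J.~Combin.~Theory Ser.~B} 1990), and it places the problem in $\mathsf{coRNC}^2$. We know of no earlier polynomial-time test that avoids Seymour's theorem.
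\end{abstract}

\maketitle

\section{Introduction}

The \emph{Spanning Circuit} problem asks whether $k$ prescribed elements of a matroid lie on a common circuit. We solve it for binary matroids.\footnote{A binary matroid is given by a matrix over $\F_2$ whose columns are the elements. A \emph{cycle} is a set of columns with sum zero, and a \emph{circuit} is a minimal nonempty cycle. See Oxley~\cite{Oxley} for background.}

The problem looks like linear algebra. The cycles form a vector space, so Gaussian elimination finds a cycle through the prescribed elements if one exists. But that cycle may fall apart into several circuits, each with only some of the elements. Minimality is not a linear condition.

Small cases and special classes are understood. For $k=2$ the question is one of matroid connectivity, and for $k=3$ Seymour~\cite{Seymour86} characterised the obstructions in binary matroids. For graphs there is a randomized $2^kN^{O(1)}$-time algorithm due to Bj\"orklund, Husfeldt, and Taslaman~\cite{BHT}. Gaven\v{c}iak, Kr\'al', and Oum~\cite{GKO} began the algorithmic study for matroids. Fomin, Golovach, Lokshtanov, and Saurabh~\cite{FGLS} then proved fixed-parameter tractability for regular matroids, using Seymour's decomposition of such matroids into graphic, cographic, and constant-size pieces~\cite{Seymour80}. Binary matroids have no such decomposition, and their case has remained open.

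Our main result matches the bound for graphs, and allows arbitrary parity constraints.

\begin{Thm}[Circuits under parity constraints]\label{thm:main}
Let a binary matroid on $N$ elements be given, together with sets $S_1,\ldots,S_k$ of elements and bits $c_1,\ldots,c_k$. Call a circuit $C$ \emph{feasible} if $|C\cap S_j|\equiv c_j\pmod 2$ for all $j$. There is a randomized algorithm, running in time $2^k(N+k)^{O(1)}$ and polynomial space, that finds a feasible circuit with probability $1-O(N^{-1})$ if one exists, and never outputs anything else as a solution.
\end{Thm}

Spanning Circuit is the case in which every $S_j$ is a singleton and every $c_j$ is $1$.

The best-known algorithmic use of Seymour's theorem is to recognise \emph{totally unimodular} matrices, those whose square submatrices all have determinant $0$ or $\pm1$. Our tools make the decomposition unnecessary there too. Fix $\omega>2$ such that $N\times N$ matrices over any commutative ring can be multiplied in $O(N^\omega)$ operations; for example, $\omega=2.372$~\cite{ADVXXZ}.

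\begin{Thm}[Testing total unimodularity]\label{thm:tu}
There is a randomized algorithm that, given a $\{0,\pm1\}$-matrix with $N$ rows and columns in total, runs in time $\tilde O(N^\omega)$, always accepts if the matrix is totally unimodular, and otherwise rejects with probability $1-O(N^{-1})$. Moreover, total unimodularity is in $\mathsf{coRNC}^2$.
\end{Thm}

\subsection{Overview of techniques}

Bj\"orklund, Husfeldt, and Kaski~\cite{BHK} detect even directed cycles with a polynomial $p$ that satisfies $2p=\per-\det$. They need the value of $p$ in characteristic two, where this identity says nothing, and they obtain it by halving in a ring of characteristic four. In particular, they show that half of a permanent with two proportional lines can be read off a determinant over an extension of the field~\cite[\S3.3]{BHK}.

We apply this idea to a different generating polynomial. A circuit of a binary matroid is determined by a system of independent linear equations over $\F_2$, and we enumerate these systems, each weighted by a function of its solution. To get at the solution, we sum a product of affine forms over the Boolean cube. Such sums are halved permanents: for an $(r+1)\times r$ integer matrix $W$ with columns $W_v$,
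\[
\sum_{x\in\{0,1\}^r}\ \prod_{i=1}^{r+1}(Wx)_i\ \equiv\ \sum_{v=1}^r\tfrac12\per\,[\,W\mid W_v\,]\pmod 2\,,
\]
because only monomials that contain every variable survive. With $k$ surplus forms there are $\binom{r+k-1}{k}$ such permanents, to be divided by powers of two up to $2^k$. Our main technical step (\S\ref{sect:enum}) handles all of them at once. We work in a ring with $k$ square-zero generators, where the whole sum becomes one Jacobian determinant.

For total unimodularity (\S\ref{sect:tu}), we
\begin{itemize}
\item[(i)] express the enumerator of the minors congruent to $2$ modulo $4$ by cubic functions of the solutions;
\item[(ii)] lower the degree to two, where the Cauchy--Binet formula applies; and
\item[(iii)] evaluate the resulting quadratic forms, each of which is one half of a simple expression, by matrix products in the characteristic-four ring of~\cite{BHK}.
\end{itemize}

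\medskip
\noindent
{\em Remark.} Both algorithms are randomized, and we do not know how to derandomize them. They are also specific to $\F_2$. We make no claim about matroids over other finite fields, or about recognising matrices whose minors are bounded by $2$.

\subsection{Related work}

Table~\ref{tab} summarises the bounds.

\begin{table}[ht]
\small
\begin{tabular}{lll}\toprule
Question & Time & Source\\\midrule
Circuit through $k$ given elements\\
\qquad graphic & $2^kN^{O(1)}$, randomized & \cite{BHT}\\
\qquad regular & $f(k)N^{O(1)}$ & \cite{FGLS}\\
\qquad binary & $2^kN^{O(1)}$, randomized & Theorem~\ref{thm:main}\\
\addlinespace[0.5ex]
Two disjoint connected subgraphs, $k$ terminals & $f(k)N^{O(1)}$ & \cite{RS}\\
 & $2^kN^{O(1)}$, randomized & Corollary~\ref{cor:dcs}\\
\addlinespace[0.5ex]
Total unimodularity & $O(N^3)$ & \cite{Truemper}\\
 & $\tilde O(N^\omega)$, randomized & Theorem~\ref{thm:tu}\\\bottomrule
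\end{tabular}
\vspace*{1mm}
\caption{Earlier bounds known to us, and the new ones.}\label{tab}
\end{table}

\noindent
{\em Circuits through prescribed elements.}
For unbounded $k$ the problem contains Hamiltonicity. For graphs and fixed $k$ it was first solved by the graph minor algorithm of Robertson and Seymour~\cite{RS}. The algorithm of~\cite{BHT} enumerates walks, and Wahlstr\"om~\cite{Wahlstrom} obtained the same bound with determinants. Geelen, Gerards, and Whittle~\cite{GGW} have announced a minor-testing algorithm for matroids over any fixed finite field. One would expect their structure theory to handle Spanning Circuit for fixed $k$, but we know of no published proof. A \emph{shortest} circuit through one given element of a binary matroid is NP-hard to find~\cite{BMvT}, so Theorem~\ref{thm:main} is unlikely to have a shortest version.

\medskip
\noindent
{\em Total unimodularity.}
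The polynomial-time tests we know of all decompose the matrix along Seymour's theorem; see Schrijver~\cite[Ch.~20]{Schrijver}. The fastest is Truemper's~\cite{Truemper}, and Walter and Truemper~\cite{WT} implemented a slower variant. Camion~\cite{Camion} characterised total unimodularity by a congruence modulo $4$ on Eulerian submatrices. Lemma~\ref{lem:mod4} is a form of his argument. What we add is a way to check all these congruences at once.

\medskip
\noindent
{\em Algebraic tools.}
Computing permanents modulo powers of two goes back to Valiant~\cite{Valiant}. Chen, Cui, Li, Miao, and Wang~\cite{CCLMW} recently evaluated the polynomial of~\cite{BHK} in $O(n^\omega)$ operations by expressing it through an inverse matrix; our \S\ref{sect:tu} is similar in spirit. Pant and Singh~\cite{PS} used identity testing to recognise Pfaffian graphs. Lemma~\ref{lem:jacobian} is a square-zero analogue of the Jacobian formula behind multivariate Lagrange inversion~\cite{Good}, and Lemma~\ref{lem:root} is Hensel lifting. The sieve in Lemma~\ref{lem:eval} is standard, cf.~\cite{Wahlstrom}.

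\section{Preliminaries}

\subsection{Commutative algebra}\label{sect:algebra}

Let $\F=\Z_2[x]/\langle g\rangle$ be the field of order $2^d$. We always have $d=O(\log N)$, so constructing $\F$ and computing in it costs only polylogarithmic factors~\cite{vzGG}. We regard $\F_2$ as a subfield of $\F$. In characteristic two, permanent and determinant coincide.

Following~\cite[\S3.1]{BHK}, let $\E=\Z_4[x]/\langle\hat g\rangle$, where $\hat g$ is $g$ with its $\{0,1\}$-coefficients read in $\Z_4$. Reduction modulo $2$ is a ring homomorphism $\pi:\E\to\F$. For $\alpha\in\F$, let $\hat\alpha\in\E$ be the preimage of degree less than $d$ with $\{0,1\}$-coefficients. Comparing coefficients shows that $2\sigma=2\sigma'$ if and only if $\pi(\sigma)=\pi(\sigma')$. Hence
\[
\half(2\sigma)=\pi(\sigma)
\]
is a well-defined map from $2\E$ to $\F$. It is computed by halving every coefficient.

We use the standard identity test: a nonzero polynomial of degree at most $\Delta$ vanishes at a uniformly random point over $\F$ with probability at most $\Delta/|\F|$~\cite{DL,Schwartz,Zippel}.

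\subsection{Circuits and near-bases}

Let $M$ be a matrix over $\F_2$ with $n\geq1$ columns and rank $n$. Its rows $m_e$ are indexed by a set $E$, and are written as column vectors in formulas. For $X\subseteq E$, let $M_X$ be the submatrix with rows $X$.

A \emph{near-basis} is a set $X$ of $n-1$ linearly independent rows. There is exactly one nonzero $z_X\in\F_2^n$ with $M_Xz_X=0$. By Cramer's rule, for any set $X$ of $n-1$ rows,
\begin{equation}\label{eq:cramer}
\det(M_X\text{ without column }i)=
\begin{cases}(z_X)_i&\text{if $X$ is a near-basis},\\ 0&\text{otherwise}.\end{cases}
\end{equation}

\begin{Lem}[Circuits from near-bases]\label{lem:circuits}
Suppose the columns of $M$ form a basis of the cycle space of a binary matroid on $E$. Then the circuits are exactly the supports of the vectors $Mz_X$, where $X$ is a near-basis.
\end{Lem}
\begin{proof}
A nonzero cycle $Mz$ supported inside the support of $Mz_X$ vanishes on $X$, so $z=z_X$. Thus $Mz_X$ is a circuit. Conversely, let $Mz$ be a circuit and let $Z=\{e:m_e\cdot z=0\}$. If $M_Zz'=0$, then $Mz'$ is supported inside the circuit, so $z'\in\{0,z\}$. Hence $M_Z$ has rank $n-1$, and $z=z_X$ for any near-basis $X\subseteq Z$.
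\end{proof}

\subsection{Enumerating near-bases}

Give each $e\in E$ an indeterminate $y_e$, and write $y^X=\prod_{e\in X}y_e$. For a function $h$ on $\F_2^n$ with values in $\F_2$ or $\F_2^n$, define the \emph{near-basis enumerator}
\begin{equation}\label{eq:mu}
\mu(h)=\sum_{X\text{ near-basis}}y^X\,h(z_X)\,.
\end{equation}
It is linear in $h$. Distinct near-bases have distinct monomials, so $\mu(h)\neq0$ if and only if $h(z_X)\neq0$ for some $X$.

Functions of degree two are easy. Let
\[
L=\sum_{e\in E}y_e\,m_em_e\tp\,,
\]
and let $\adj L$ be its adjugate.

\begin{Lem}[Degree two]\label{lem:cb}
We have $\det L=\sum_B y^B$, summed over the sets $B$ of $n$ independent rows, and $(\adj L)_{ij}=\mu(z_iz_j)$ for all $i,j\in[n]$.
\end{Lem}
\begin{proof}
Apply the Cauchy--Binet formula to $L=M\tp\operatorname{diag}(y)M$ and to its submatrices of order $n-1$, and use~\eqref{eq:cramer}.
\end{proof}

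\section{Enumerating circuits under parity constraints}\label{sect:enum}

Let $h_1,\ldots,h_k:\F_2^n\to\F_2$ be affine functions. This section evaluates
\begin{equation}\label{eq:phi}
\Phi_i=\mu(z_i\,h_1h_2\cdots h_k)
\end{equation}
at a given point $y\in\F^E$. By symmetry we take $i=n$ and write $\Phi=\Phi_n$.

Put $r=n-1$, and split each row as $m_e=(a_e,b_e)$ with $a_e\in\F_2^r$ and $b_e\in\F_2$. Call $B\subseteq E$ a \emph{base} if $(a_e)_{e\in B}$ is a basis of $\F_2^r$. Let $x_B$ be the solution of the equations $a_e\cdot x=b_e$ for $e\in B$. By~\eqref{eq:cramer}, the bases are exactly the near-bases with $(z_B)_n=1$, and for them $z_B=(x_B,1)$. Hence
\begin{equation}\label{eq:affine}
\Phi=\sum_{B\text{ base}}y^B\prod_{j=1}^kh_j(x_B,1)\,.
\end{equation}
Write $h_j(x,1)=h_{j0}+\sum_{v=1}^rh_{jv}x_v$, and let
\[
H=\sum_{e\in E}y_e\,a_ea_e\tp\,.
\]
As in Lemma~\ref{lem:cb}, $\det H=\sum_{B\text{ base}}y^B$. For the rest of the section, $y\in\F^E$ is a point at which $H$ is invertible.

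\subsection{Adjoining square-zero generators}

Define the commutative rings
\[
R=\F[t_1,\ldots,t_k]/\langle t_1^2,\ldots,t_k^2\rangle\,,\qquad
\Lambda=R[w_1,\ldots,w_r]/\langle w_1^2,\ldots,w_r^2\rangle\,.
\]
Let $\nn=\langle t_1,\ldots,t_k\rangle\subseteq R$, so that $\nn^{k+1}=0$. Squaring is additive in characteristic two. Therefore every element of $R$ or $\Lambda$ with zero constant term squares to zero.

Let $\epsilon=(\epsilon_1,\ldots,\epsilon_r)$ have all its entries in $\nn$. Since $\epsilon_i^2=0$ and $(w_i+\epsilon_i)^2=0$, both substitutions $u\mapsto u(\epsilon)$ and $u\mapsto u(w+\epsilon)$ are well-defined $R$-algebra homomorphisms on $\Lambda$. Define $D_iu(\epsilon)\in R$ by
\begin{equation}\label{eq:taylor}
u(w+\epsilon)=u(\epsilon)+\sum_{i=1}^rD_iu(\epsilon)\,w_i+(\text{terms of degree at least two in $w$})\,.
\end{equation}
For $u_1,\ldots,u_r\in\Lambda$, let $J(\epsilon)$ be the matrix with entries $J(\epsilon)_{vi}=D_iu_v(\epsilon)$. Square brackets denote extraction of a coefficient.

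\begin{Lem}[A product reduces to a determinant]\label{lem:jacobian}
Let $u_0,u_1,\ldots,u_r\in\Lambda$, and suppose $u_v(\epsilon)=0$ for $v=1,\ldots,r$. Then
\[
[w_1\cdots w_r]\,u_0u_1\cdots u_r=u_0(\epsilon)\det J(\epsilon)\,.
\]
\end{Lem}
\begin{proof}
The substitution $w\mapsto w+\epsilon$ sends a squarefree monomial in $w$ to itself plus terms of lower degree. So it preserves the coefficient of $w_1\cdots w_r$. After the substitution, none of $u_1,\ldots,u_r$ has a term of degree zero in $w$. A term of degree $r$ in the product must therefore take a linear term from each of them, and the term $u_0(\epsilon)$ from $u_0$. The product of the $r$ linear parts is $\per J(\epsilon)\,w_1\cdots w_r$, and $\per J(\epsilon)=\det J(\epsilon)$.
\end{proof}

\begin{Lem}[Finding the common zero]\label{lem:root}
Let $u=(u_1,\ldots,u_r)$ satisfy $u_v(0)\in\nn$ for all $v$, and $J(0)\equiv H\pmod\nn$. Define
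\[
\epsilon^{(0)}=0\,,\qquad \epsilon^{(\ell+1)}=\epsilon^{(\ell)}+H^{-1}u(\epsilon^{(\ell)})\,.
\]
Then $\epsilon^{(k)}$ has its entries in $\nn$, and $u(\epsilon^{(k)})=0$.
\end{Lem}
\begin{proof}
We show by induction that $\epsilon^{(\ell)}\equiv0\pmod\nn$ and $u(\epsilon^{(\ell)})\equiv0\pmod{\nn^{\ell+1}}$. This holds for $\ell=0$. Let $\epsilon=\epsilon^{(\ell)}$ and $\delta=H^{-1}u(\epsilon)$, so the entries of $\delta$ lie in $\nn^{\ell+1}$. Substitute $w=\delta$ in~\eqref{eq:taylor}. A product of two entries of $\delta$ lies in $\nn^{\ell+2}$, and $J(\epsilon)\equiv J(0)\equiv H\pmod\nn$. Thus
\[
u(\epsilon+\delta)\equiv u(\epsilon)+H\delta=2u(\epsilon)=0\pmod{\nn^{\ell+2}}\,.
\]
The lemma follows because $\nn^{k+1}=0$.
\end{proof}

\subsection{Reduction to a determinant over $R$}

Let $\xi_e=\sum_{v=1}^ra_{ev}w_v\in\Lambda$, and define
\begin{equation}\label{eq:U}
\begin{split}
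U_0&=\prod_{j=1}^k(1+h_{j0}t_j)\prod_{e\in E}\bigl(1+(1+b_e)y_e\xi_e\bigr)\,,\\
U_v&=\prod_{j=1}^k(1+h_{jv}t_j)\prod_{e\in E}(1+a_{ev}y_e\xi_e)\qquad(v=1,\ldots,r)\,.
\end{split}
\end{equation}

\begin{Lem}[The enumerator as a product]\label{lem:product}
We have
\[
\Phi=[t_1\cdots t_k][w_1\cdots w_r]\ U_0\prod_{v=1}^r(1+U_v)\,.
\]
\end{Lem}
\begin{proof}
For $x\in\F_2^r$, let
\[
F(x)=\prod_{j=1}^k\bigl(1+h_j(x,1)t_j\bigr)\prod_{e\in E}\bigl(1+(1+b_e+a_e\cdot x)y_e\xi_e\bigr)\,.
\]
The coefficient of $t_1\cdots t_k$ in the first product is $\prod_jh_j(x,1)$. The coefficient of $w_1\cdots w_r$ in the second product is
\[
\sum_{B\subseteq E,\ |B|=r}y^B\,\det(a_e)_{e\in B}\prod_{e\in B}(1+b_e+a_e\cdot x)\,.
\]
A summand equals $y^B$ if $B$ is a base and $x=x_B$, and it is zero otherwise. By~\eqref{eq:affine},
\[
\Phi=[t_1\cdots t_k][w_1\cdots w_r]\sum_{x\in\F_2^r}F(x)\,.
\]
If $\nu^2=0$, then $(1+\alpha\nu)(1+\beta\nu)=1+(\alpha+\beta)\nu$. Applying this to every factor gives $F(x)=U_0\prod_{v:\,x_v=1}U_v$. Summing over $x$ gives $U_0\prod_v(1+U_v)$.
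\end{proof}

Put $u_v=1+U_v$ for $v=1,\ldots,r$. By~\eqref{eq:U}, $u_v(0)\in\nn$, and the coefficient of $w_i$ in $u_v$ is congruent to $\sum_ey_ea_{ev}a_{ei}=H_{vi}$ modulo $\nn$. So Lemma~\ref{lem:root} yields an $\epsilon$ with $U_v(\epsilon)=1$ for $v=1,\ldots,r$.

\begin{Lem}[The enumerator as a determinant]\label{lem:det}
With this $\epsilon$, let $\theta_e=1+y_e\xi_e(\epsilon)\in R$. Then
\begin{equation}\label{eq:main}
\Phi=[t_1\cdots t_k]\ U_0(\epsilon)\,\det\Bigl(\sum_{e\in E}y_e\theta_e\,a_ea_e\tp\Bigr)\,.
\end{equation}
\end{Lem}
\begin{proof}
Since $\theta_e^2=1$, we have
\[
1+y_e\xi_e(w+\epsilon)=\theta_e+y_e\xi_e=\theta_e(1+y_e\theta_e\xi_e)\,.
\]
Each $a_{ev}$ is $0$ or $1$, and $U_v(\epsilon)=1$. Therefore
\[
U_v(w+\epsilon)=U_v(\epsilon)\prod_e(1+a_{ev}y_e\theta_e\xi_e)=\prod_e(1+a_{ev}y_e\theta_e\xi_e)\,.
\]
Reading off linear terms gives $J(\epsilon)_{vi}=\sum_ey_e\theta_ea_{ev}a_{ei}$. Now combine Lemma~\ref{lem:product} with Lemma~\ref{lem:jacobian}, taking $u_0=U_0$.
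\end{proof}

\subsection{Evaluation in polynomial space}

An element of $R$ has $2^k$ coefficients, but we never need to store one.

\begin{Lem}[Evaluating the enumerator]\label{lem:eval}
Given $y\in\F^E$ at which $H$ is invertible, the value $\Phi(y)$ can be computed deterministically with $2^k(|E|+k)^{O(1)}$ operations in $\F$ and in polynomial space.
\end{Lem}
\begin{proof}
Compute $H^{-1}$ over $\F$. Consider the program that runs the $k$ iterations of Lemma~\ref{lem:root}, evaluating each $U_v(\epsilon)$ by~\eqref{eq:U}, and then computes the product in~\eqref{eq:main} with Berkowitz's division-free determinant algorithm~\cite{Berkowitz}. It starts from $t_1,\ldots,t_k$ and constants in $\F$, and makes polynomially many additions and multiplications.

Over the polynomial ring $\F[t_1,\ldots,t_k]$, this program defines a polynomial $P$. The image of $P$ in $R$ is the product in~\eqref{eq:main}, so $\Phi(y)=[t_1\cdots t_k]P$. For a new indeterminate $\lambda$,
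\[
[t_1\cdots t_k]P=[\lambda^k]\sum_{\sigma\in\{0,1\}^k}P(\lambda\sigma_1,\ldots,\lambda\sigma_k)\,.
\]
Indeed, a monomial of degree $k$ other than $t_1\cdots t_k$ omits a variable, and so is counted an even number of times. We obtain the $2^k$ summands one after another by running the program over $\F[\lambda]/\langle\lambda^{k+1}\rangle$.
\end{proof}

\section{An efficient randomized algorithm for spanning circuit}

We now prove Theorem~\ref{thm:main}. Let $E$ be the set of the $N$ elements; we may assume $N\geq2$.

\begin{itemize}
\item[(S1)]
Compute a matrix $M$ whose $n$ columns form a basis of the cycle space. If $n=0$, report that there is no circuit. Set $d\leftarrow\lceil3\log_2N\rceil$ and
\[
h_j(z)=1+c_j+\sum_{e\in S_j}m_e\cdot z\qquad(j=1,\ldots,k)\,.
\]
[The cycle $Mz$ meets constraint $j$ exactly when $h_j(z)=1$. Every $z_X$ has a nonzero coordinate. So by Lemma~\ref{lem:circuits}, a feasible circuit exists if and only if some $\Phi_i$ in~\eqref{eq:phi} is a nonzero polynomial.]

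\item[(S2)]
For $i\in[n]$ and $Z\subseteq E$, define $\textsc{Test}(i,Z)$ as follows. Draw $y_e\in\F$ independently and uniformly for $e\in Z$, and set $y_e=0$ for $e\notin Z$. Form the matrix $H$ for coordinate $i$. If it is singular, answer no. Otherwise compute $\Phi_i(y)$ by Lemma~\ref{lem:eval}, and answer yes if and only if the value is nonzero.\\{}
[A yes proves that $Z$ contains the index set $X$ of a monomial $y^X$ of $\Phi_i$. If $Z$ contains such a set, then $\Phi_i$ and $\det H$ both remain nonzero polynomials when the variables outside $Z$ are set to zero. Each has degree $n-1$, so the test errs with probability at most $2n/|\F|\leq2N^{-2}$.]

\item[(S3)]
Find an $i$ for which $\textsc{Test}(i,E)$ answers yes. If there is none, report that no feasible circuit exists.

\item[(S4)]
Set $Z\leftarrow E$. For each $e\in E$ in turn, remove $e$ from $Z$ if $\textsc{Test}(i,Z\setminus\{e\})$ answers yes.\\{}
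[If no test errs, the final $Z$ is minimal among the sets that contain the index set of a monomial. So $Z$ is itself such an index set.]

\item[(S5)]
If $Z$ is a near-basis and the support of $Mz_Z$ is feasible, output this support. Otherwise report failure.
\end{itemize}

There are at most $2N$ tests, so all of them are correct with probability at least $1-4/N$. Lemma~\ref{lem:eval} gives the time and space bounds. This proves Theorem~\ref{thm:main}.

\section{A faster randomized algorithm for total unimodularity}\label{sect:tu}

Let $A$ be a $\{0,\pm1\}$-matrix with $n\geq1$ columns. Let $M$ be the \emph{integer} matrix obtained by stacking three copies of the $n\times n$ identity matrix on top of $A$, and let $E$ index its rows. Up to sign, the nonzero $n\times n$ minors of $M$ are $1$ and the nonzero subdeterminants of $A$.

Near-bases, $\mu$, and $L$ refer to $M$ modulo $2$. A subscript $e$ or $ef$ on $\mu$ or $L$ means that $y_e$, or both $y_e$ and $y_f$, are set to zero. The three identity blocks ensure that $L$, $L_e$, and $L_{ef}$ are all invertible over the field $\F_2(y)$ of rational functions.

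\subsection{Enumerating minors modulo four}

We use Gomory's criterion~\cite[Theorem~19.3]{Schrijver}: \emph{a $\{0,\pm1\}$-matrix is totally unimodular if and only if no square submatrix has determinant $\pm2$.} Consequently, $A$ is totally unimodular if and only if the polynomial
\begin{equation}\label{eq:psi}
\Psi=\sum_{\substack{Y\subseteq E,\ |Y|=n\\ \det M_Y\,\equiv\,2\ (\mathrm{mod}\ 4)}}y^Y\ \in\F_2[y]
\end{equation}
is zero.

\begin{Lem}[Determinants modulo four]\label{lem:mod4}
Let $W$ be an $n\times n$ integer matrix with rank $\rho$ modulo $2$. If $\rho=n$, then $\det W$ is odd. If $\rho\leq n-2$, then $\det W\equiv0\pmod4$. If $\rho=n-1$, then
\[
\det W\equiv u\tp Wz\pmod4\,,
\]
where $u,z\in\{0,1\}^n$ are the nonzero left and right null vectors of $W$ modulo $2$.
\end{Lem}
\begin{proof}
The first claim is clear. If $\rho\leq n-2$, unimodular row operations make two rows even, which proves the second.

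Let $\rho=n-1$, and choose $i,j$ with $u_i=z_j=1$. Since $\adj W\equiv zu\tp\pmod2$, the minor that omits row $i$ and column $j$ is odd. Add to row $i$ the other rows selected by $u$, and then add to column $j$ the other columns selected by $z$. This changes neither that minor nor the determinant. Row $i$ and column $j$ are now even, and they meet in the entry $u\tp Wz$. A term of the determinant that avoids this entry has two even factors. Modulo $4$, the determinant is therefore an odd multiple of the even number $u\tp Wz$.
\end{proof}

For $z\in\{0,1\}^n$, let $s_e(z)=\sum_iM_{ei}z_i\in\Z$, and let $q_e(z)=\binom{s_e(z)}{2}\bmod2$. If $s_e(z)$ is even, then $q_e(z)\equiv s_e(z)/2\pmod 2$. Expanding the binomial coefficient and using $z_i^2=z_i$ gives $q_e(z)=Q_e(zz\tp)$. Here $Q_e$ is the linear functional on symmetric matrices defined by
\begin{equation}\label{eq:Q}
Q_e(S)=\sum_{i}\binom{M_{ei}}{2}S_{ii}+\sum_{i<j}M_{ei}M_{ej}S_{ij}\,.
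\end{equation}

The next two proofs use the same grouping. Consider the pairs $(X,e)$ such that
\begin{equation}\label{eq:pairs}
X\text{ is a near-basis},\qquad e\notin X,\qquad m_e\cdot z_X=0\text{ in }\F_2\,.
\end{equation}
For such a pair, $Y=X\cup\{e\}$ has $n$ rows and rank $n-1$ modulo $2$. Conversely, any such $Y$ has a unique nonempty subset $C_Y$ whose rows sum to zero modulo $2$, and a unique nonzero null vector $z_Y$. The pairs that give rise to $Y$ are exactly $(Y\setminus\{e\},e)$ for $e\in C_Y$, and all of them have $z_X=z_Y$.

\begin{Lem}[Minors from near-bases]\label{lem:psi}
We have
\[
\Psi=\sum_{e\in E}y_e\,\mu_e\bigl((1+m_e\cdot z)\,q_e\bigr)\,.
\]
\end{Lem}
\begin{proof}
The right-hand side is the sum of $y^{X\cup\{e\}}q_e(z_X)$ over the pairs~\eqref{eq:pairs}. So only sets $Y$ of rank $n-1$ occur, and $y^Y$ has coefficient $\sum_{e\in C_Y}q_e(z_Y)$. Each $s_e(z_Y)$ with $e\in Y$ is even. Hence this coefficient is $\frac12u\tp M_Yz_Y$ modulo $2$, where $u$ is the indicator vector of $C_Y$. Now apply Lemma~\ref{lem:mod4}.
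\end{proof}

\subsection{Lowering the degree}

The functions in Lemma~\ref{lem:psi} are cubic. The following identity removes one linear factor at the price of deleting one row.

\begin{Lem}[Removing a linear factor]\label{lem:lower}
For every $h:\F_2^n\to\F_2$,
\[
L\,\mu(z\,h)=\sum_{e\in E}y_e\,m_e\,\mu_e(h)\,.
\]
\end{Lem}
\begin{proof}
The left-hand side is $\sum_ey_em_e\,\mu((m_e\cdot z)h)$. We may replace $\mu$ by $\mu_e$ here, since $m_e\cdot z_X=0$ when $e\in X$. The difference of the two sides is then the sum of $y^{X\cup\{e\}}m_e\,h(z_X)$ over the pairs~\eqref{eq:pairs}. In this sum, the coefficient of $y^Y$ is $h(z_Y)\sum_{e\in C_Y}m_e=0$.
\end{proof}

Set $y_e=0$ in Lemma~\ref{lem:lower}, take $h=q_e$, and multiply by $m_e\tp L_e^{-1}$. This gives
\[
\mu_e\bigl((m_e\cdot z)q_e\bigr)=\sum_{f\neq e}y_f\,(m_e\tp L_e^{-1}m_f)\,\mu_{ef}(q_e)\,.
\]
By Lemma~\ref{lem:cb}, $\mu_e(q_e)=Q_e(\adj L_e)$ and $\mu_{ef}(q_e)=Q_e(\adj L_{ef})$. So Lemma~\ref{lem:psi} becomes
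\begin{equation}\label{eq:psi2}
\Psi=\sum_{e}y_e\Bigl(Q_e(\adj L_e)+\sum_{f\neq e}y_f\,(m_e\tp L_e^{-1}m_f)\,Q_e(\adj L_{ef})\Bigr)\,.
\end{equation}

All matrices in~\eqref{eq:psi2} are low-rank updates of $L$. Write
\begin{equation}\label{eq:data}
D=\det L,\quad G=L^{-1},\quad p_e=Gm_e,\quad T_{ef}=m_e\cdot p_f,\quad \tau_e=1+y_eT_{ee}\,,
\end{equation}
and define three tables:
\begin{equation}\label{eq:tables}
\alpha_e=Q_e(G)\,,\qquad\beta_{ef}=Q_e(p_fp_f\tp)\,,\qquad\gamma_{ef}=Q_e(p_ep_f\tp+p_fp_e\tp)\,.
\end{equation}

\begin{Lem}[A closed form]\label{lem:closed}
We have $\det L_e=D\tau_e$ and
\begin{equation}\label{eq:closed}
\Psi=D\sum_ey_e\Bigl(\tau_e\alpha_e+y_e\beta_{ee}+\frac1{\tau_e}\sum_{f\neq e}y_fT_{ef}\,\kappa_{ef}\Bigr)\,,
\end{equation}
where
\[
\kappa_{ef}=(\tau_e\tau_f+y_ey_fT_{ef}^2)\,\alpha_e+y_e\tau_f\,\beta_{ee}+y_f\tau_e\,\beta_{ef}+y_ey_fT_{ef}\,\gamma_{ef}\,.
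\]
\end{Lem}
\begin{proof}
In characteristic two, $L_e=L+y_em_em_e\tp$. The matrix determinant lemma and the Sherman--Morrison formula give $\det L_e=D\tau_e$ and $L_e^{-1}=G+(y_e/\tau_e)p_ep_e\tp$. Hence
\[
\adj L_e=D(\tau_eG+y_ep_ep_e\tp)\,,\qquad m_e\tp L_e^{-1}m_f=T_{ef}/\tau_e\,.
\]
Similarly, $L_{ef}=L+y_em_em_e\tp+y_fm_fm_f\tp$. With $\delta=\tau_e\tau_f+y_ey_fT_{ef}^2$, the rank-two versions of the same formulas give $\det L_{ef}=D\delta$ and
\[
L_{ef}^{-1}=G+
\begin{pmatrix}p_e&p_f\end{pmatrix}
\begin{pmatrix}\tau_e/y_e&T_{ef}\\T_{ef}&\tau_f/y_f\end{pmatrix}^{-1}
\begin{pmatrix}p_e&p_f\end{pmatrix}\tp .
\]
Inverting the $2\times2$ matrix, we obtain
\[
\adj L_{ef}=D\bigl(\delta G+y_e\tau_f\,p_ep_e\tp+y_f\tau_e\,p_fp_f\tp+y_ey_fT_{ef}\,(p_ep_f\tp+p_fp_e\tp)\bigr)\,.
\]
Thus $Q_e(\adj L_{ef})=D\kappa_{ef}$. Substituting into~\eqref{eq:psi2} completes the proof.
\end{proof}

The only denominators in~\eqref{eq:closed} are products of $D$ and the polynomials $\det L_e$. The identity therefore holds at every point $y\in\F^E$ where $D$ and all $\tau_e$ are nonzero.

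\subsection{Halving in characteristic four}

It remains to fill in the tables~\eqref{eq:tables}. There are $|E|^2$ entries $\beta_{ef}$, and each is a sum over pairs $i<j$. Such a sum is one half of a square minus its diagonal terms, which lets us use the ring $\E$ of \S\ref{sect:algebra}.

\begin{Lem}[Computing the tables]\label{lem:tables}
Given $G$, the vectors $p_e$, and $T$ over $\F$, all values in~\eqref{eq:tables} can be computed with $O(|E|^\omega)$ operations in $\F$ and $\E$.
\end{Lem}
\begin{proof}
Let $S$ be any symmetric matrix over $\E$. Reading the integers $M_{ei}$ in $\E$, we get from~\eqref{eq:Q} that
\[
\sum_{i,j}M_{ei}M_{ej}S_{ij}-\sum_iM_{ei}S_{ii}=2Q_e(S)\,.
\]
Applying $\half$ to the left-hand side thus gives $Q_e(\pi(S))$. Take for $S$ first the entrywise lift $\hat G$, and then $\hat p_f\hat p_f\tp$. This gives
\begin{align*}
\alpha_e&=\half\Bigl((M\hat GM\tp)_{ee}-\sum_iM_{ei}\hat G_{ii}\Bigr)\,,\\
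\beta_{ef}&=\half\Bigl(\bigl(\textstyle\sum_iM_{ei}\hat p_{fi}\bigr)^2-\sum_iM_{ei}\hat p_{fi}^{\,2}\Bigr)\,.
\end{align*}
The matrix $p_ep_f\tp+p_fp_e\tp$ has zero diagonal over $\F$. So~\eqref{eq:Q} gives directly
\[
\gamma_{ef}=\sum_{i\neq j}M_{ei}M_{ej}\,p_{ei}p_{fj}=T_{ee}T_{ef}+\sum_i(M_{ei}p_{ei})\,p_{fi}\,.
\]
Each of the three formulas takes, for all $e$ and $f$ together, a constant number of matrix products and $O(|E|^2)$ further operations.
\end{proof}

\subsection{The algorithm}

\begin{itemize}
\item[(U1)]
Form $M$ from $A$, and set $d\leftarrow\lceil3\log_2|E|\rceil$.\\{}
[Here $N\leq|E|\leq3N$.]
\item[(U2)]
Draw $y\in\F^E$ uniformly at random.
\item[(U3)]
Compute $L$ and the quantities in~\eqref{eq:data}. If $D=0$ or some $\tau_e=0$, accept.\\{}
[Determinant and inverse take $O(n^\omega)$ field operations~\cite{IMH}. The rest consists of matrix products.]
\item[(U4)]
Compute the tables by Lemma~\ref{lem:tables}, and then $\Psi(y)$ by~\eqref{eq:closed}.
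\item[(U5)]
Reject if $\Psi(y)\neq0$, and accept otherwise.\\{}
[If $A$ is totally unimodular, then $\Psi=0$ and we always accept. Otherwise $\Psi\cdot D\cdot\prod_e\det L_e$ is a nonzero polynomial of degree $n(|E|+2)$, and we reject unless it vanishes at $y$. That happens with probability $O(N^{-1})$.]
\end{itemize}

The running time is $\tilde O(N^\omega)$. Each step consists of a constant number of matrix products, determinants, inverses, sums, and entrywise operations, over rings whose elements have $O(\log N)$ bits. With the algorithm of Berkowitz~\cite{Berkowitz} for determinant and inverse, all of these are in $\mathsf{NC}^2$. The polynomial $g$ can be found by testing all $N^{O(1)}$ candidates in parallel. This proves Theorem~\ref{thm:tu}.

\section{Disjoint connected subgraphs and circuit sizes}

We close with two consequences of \S\ref{sect:enum}. The first concerns a graph problem that is NP-complete for unbounded $k$~\cite{HPW} and fixed-parameter tractable by graph minor theory~\cite{RS}. We know of no earlier algorithm for it that is single-exponential in $k$.

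\begin{Cor}[Two disjoint connected subgraphs]\label{cor:dcs}
Let a connected graph with $N$ edges be given, together with disjoint nonempty vertex sets $Z_1,Z_2$ of total size $k$. In randomized time $2^kN^{O(1)}$ we can find vertex-disjoint connected subgraphs containing $Z_1$ and $Z_2$, respectively, if they exist.
\end{Cor}
\begin{proof}
Two such subgraphs can be grown until they partition the vertex set. So they exist if and only if some bond, that is, some cut with two connected sides, has $Z_1$ on one side and $Z_2$ on the other. The bonds are the circuits of the cographic matroid, which is binary.

Fix a vertex $v_0\in Z_1$ and, for each other terminal $v$, a path from $v_0$ to $v$. A cut separates $v$ from $v_0$ exactly when it contains an odd number of edges of this path. Apply Theorem~\ref{thm:main} to the resulting $k-1$ parity constraints.
\end{proof}

\begin{Cor}[Circuit size modulo a power of two]
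For every fixed $\ell$, we can decide in randomized polynomial time whether a binary matroid has a circuit whose size is congruent to a given $c$ modulo $2^\ell$.
\end{Cor}
\begin{proof}
Assume $0\leq c<2^\ell$. By Lucas's theorem, $|C|\equiv c\pmod{2^\ell}$ if and only if $\binom{|C|}{2^j}\equiv\binom{c}{2^j}\pmod2$ for all $j<\ell$. If $C$ is the support of $Mz$, then $\binom{|C|}{2^j}\bmod2$ is the elementary symmetric polynomial of degree $2^j$ in the bits $m_e\cdot z$. The indicator $h(z)$ of the congruence is therefore a sum of $N^{O(2^\ell)}$ products, each of fewer than $2^\ell$ linear functions.

Since $\mu$ is linear, Lemma~\ref{lem:eval} evaluates $\mu(z_ih)$ term by term at a common random point. By Lemma~\ref{lem:circuits}, the required circuit exists if and only if $\mu(z_ih)\neq0$ for some $i$. The error analysis is the one in (S2).
\end{proof}

\end{document}
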